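\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\LL{\mathbb{L}}
\newcommand\Tlog{\mathbb{T}_{\log}}
\newcommand\fL{\mathfrak{L}}
\newcommand\fN{\mathfrak{N}}
\newcommand\g{\mathfrak{g}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\cO{\mathcal{O}}
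\newcommand\bi{\mathbf{i}}
\newcommand\bk{\mathbf{k}}

\title{The Logarithmic Monomials of Transseries and Hyperseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the differential field $\T$ of transseries remains model complete and decidable after adding predicates for its subfield $\Tlog$ of logarithmic transseries and for the group $\fL$ of logarithmic monomials. The structure induced on $\fL$ is just the asymptotic couple $(\Gamma_{\log},\psi)$ with real scalars. Behind this is an Ax--Kochen--Ershov theorem with cross-section for a class of $H$-fields that contains the fields of logarithmic hyperseries of every limit length: the theory of such a field, monomials included, depends only on the theory of the ordered set $\Psi$. In particular these fields of hyperseries are decidable, and we classify them up to elementary equivalence.
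\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent
The model theory of the differential field $\T$ of transseries~\cite{ADH} ignores the monomials from which transseries are built. There is a good reason for this: with a predicate for all monomials, $\N$ becomes definable (see Section~\ref{final}). We show here that the \emph{logarithmic} monomials, the classical scale of power products of iterated logarithms, can be kept without losing decidability, even when the logarithm is iterated transfinitely. First we introduce the objects involved.

\medskip\noindent
The sequence $\ell_0=x$, $\ell_1=\log x$, $\ell_2=\log\log x,\dots$ is continued in~\cite{DHK} by a symbol $\ell_\xi$ for each ordinal $\xi$. For a limit ordinal $\eta$ this leads to the field $\LL(\eta)$ of \textbf{logarithmic hyperseries of length $\eta$}, as follows:
\begin{enumerate}
\item For an ordinal $\nu$, let $\fL_\nu$ be the lexicographically ordered group of all formal products $\prod_{\xi\le\nu}\ell_\xi^{r_\xi}$ with real exponents.
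\item The ordered valued field $\LL(\eta)$ is the union of the Hahn fields $\R[[\fL_\nu]]$ with $\nu<\eta$. Its monomial group is $\bigcup_{\nu<\eta}\fL_\nu$.
\item Its derivation respects infinite sums and is given on monomials, with $f^\dagger:=f'/f$, by
\[
\Big(\prod_\xi\ell_\xi^{r_\xi}\Big)^\dagger=\sum_\xi r_\xi\,\ell_\xi^\dagger,\qquad \ell_\xi^\dagger=\prod_{\rho\le\xi}\ell_\rho^{-1}.
\]
\end{enumerate}
For $\eta=\omega$ we get the subfield $\Tlog$ of $\T$, with its group $\fL$ of logarithmic monomials. The valuation $v$ identifies $\fL$ with the value group $\Gamma_{\log}$ of $\Tlog$, and the logarithmic derivative induces a map $\psi$ on $\Gamma_{\log}\setminus\{0\}$. Gehret~\cite{G} proved quantifier elimination for the asymptotic couple $(\Gamma_{\log},\psi)$ and showed that the image $\Psi$ of $\psi$ is a pure, stably embedded ordered set. Our first theorem says that the whole of $\T$ adds nothing to this picture except real scalars.

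\begin{thmA}
The expansion $(\T,\Tlog,\fL)$ of the ordered valued differential field $\T$ by two unary predicates is model complete and decidable. Moreover, in this structure:
\begin{enumerate}
\item every definable subset of $\Tlog^n$ is definable in $(\Tlog,\fL)$;
\item every definable subset of $\R^m\times\fL^n$ is definable in $(\Gamma_{\log},\psi)$, with the ordered field $\R$ as a second sort acting by scalar multiplication;
\item every definable subset of $\R^m\times\{\ell_0,\ell_1,\dots\}^n$ is a finite union of products of a semialgebraic set with a set definable in $(\N;<)$.
\end{enumerate}
\end{thmA}

\noindent
For instance, one can decide, given a system of algebraic differential equations over $\Q(x)$, whether every nonzero coordinate of each solution in $\T$ is asymptotic to $c\,\ell_0^{r_0}\cdots\ell_n^{r_n}$ for some $n$ and some reals $c,r_0,\dots,r_n$.

\medskip\noindent
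Theorem~A rests on a general result about \emph{logarithmic fields}. These are $H$-fields equipped with a monomial group that behaves like that of $\LL(\eta)$; see Definition~\ref{logfield}. The monomial group is part of the structure.

\begin{thmB}
Let $K$ and $L$ be newtonian logarithmic fields. Then $K\equiv L$ iff $\Psi_K\equiv\Psi_L$ as ordered sets. If $K\subseteq L$, then $K\preccurlyeq L$ iff $\Psi_K\preccurlyeq\Psi_L$. If the ordered set $\Psi_K$ has a decidable theory, then so does $K$.
\end{thmB}

\begin{corC}
Each $\LL(\eta)$, with its monomial group, is decidable. For limit ordinals $\eta<\theta$ we have $\LL(\eta)\equiv\LL(\theta)$ iff $\eta\ge\omega^\omega$ and $\eta,\theta$ have the same remainder modulo $\omega^\omega$. The $\LL(\eta)$ with $\eta$ a multiple of $\omega^\omega$ form an elementary chain, whose union is the field of all logarithmic hyperseries.
\end{corC}

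\noindent
The closest earlier work is~\cite{G}, its sequel~\cite{GKP} on definable sets in the asymptotic couple, and Gehret's thesis~\cite{Gthesis}. The thesis sets out a program for the conjecture in~\cite{ADH} that $\Tlog$ is model complete as a valued differential field, and it introduces the idea of asking for best approximations by logarithmic derivatives, which lies behind our axiom (L4). Our theorems concern richer structures. Decidability passes to their reducts, but we assert model completeness only in the language stated. That $\LL(\eta)$ is a newtonian $H$-field goes back to~\cite{DHK}. Part (2) of Theorem~A contrasts with~\cite{Revisit}, where $\T$ is shown to induce more structure on its own value group than the asymptotic couple with scalars provides. Theorem~B is modeled on the theorem of Ax--Kochen~\cite{AK} and Ershov~\cite{Ershov}, and naming a sparse multiplicative group in a tame field has its prototype in~\cite{powers}.

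\medskip\noindent
The difficulty is that a new monomial in an extension has a logarithmic derivative resembling an infinite sum $\sum c_\xi\ell_\xi^\dagger$, and we must show that such sums satisfy no unexpected differential equations, not even approximately. The Linearization Lemma~\ref{linearization} reduces this to \emph{linear} equations, by a variant of Kaplansky's use of Taylor expansions~\cite{Kaplansky}. Linear equations can be split into components, which is done in Section~\ref{linear}. Our use of iterated logarithmic derivatives follows~\cite[Section~16.1]{ADH}, and the passage from $\Tlog$ to $\T$ uses Baur's separated extensions~\cite{Baur}.

\subsection{Conventions}
The letters $j,k,l,m,n$ denote natural numbers, and ``definable'' allows parameters. As in~\cite{G}, a \textbf{successor set} is a totally ordered set in which each element has an immediate successor. For $\gamma$ in an ordered abelian group, $[\gamma]$ is its archimedean class, and $\gamma=\beta+o(\beta)$ means $[\gamma-\beta]<[\beta]$. In a valued field, $f\preceq g$, $f\prec g$, $f\asymp g$ and $f\sim g$ stand for $vf\ge vg$, $vf>vg$, $vf=vg$ and $f-g\prec g$. The valuation of a tuple is the least valuation of its entries. For a tuple $A$ of linear differential operators we put $Az:=\sum_kA_k(z_k)$. We write $K\langle X\rangle$ for the differential field generated by $X$ over $K$. Subscripts, as in $C_K,\Gamma_K,\Psi_K$, indicate the field to which an object belongs.

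\section{Logarithmic Fields}

\noindent
Here we collect what we need about $H$-fields, define logarithmic fields, and give the two main examples.

\medskip\noindent
An \textbf{$H$-field} is an ordered differential field $K$, with constant field $C$, in which $f>C$ implies $f'>0$, and in which each element of the convex hull of $C$ differs from a constant by an element of the maximal ideal of this convex hull. The convex hull is the valuation ring of a valuation $v\colon K^\times\to\Gamma$. Setting $\psi(vf):=v(f^\dagger)$ for $f\not\asymp1$ gives an $H$-asymptotic couple $(\Gamma,\psi)$, and $\Psi$ denotes the image of $\psi$. We use the following rules freely~\cite[Chapters~9, 10]{ADH}:
\begin{itemize}
\item if $\psi(\beta)<\psi(\gamma)$, then $[\beta]>[\gamma]$ and $\psi(\beta+\gamma)=\psi(\beta)$;
\item if $f\preceq g\not\asymp1$, then $f'\preceq g'$, and if $f\asymp 1$, then $v(f^\dagger)>\Psi$;
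\item if $0\ne f\not\asymp1$, then $f\succ1$ iff $f^\dagger>0$;
\item a differential subfield containing $C$ is again an $H$-field.
\end{itemize}
We call $K$ \textbf{grounded} if $\Psi$ has a largest element. For the notions \emph{$\omega$-free}, \emph{newtonian} and \emph{Liouville closed} we refer to~\cite{ADH}. An $H$-field with all three properties is \textbf{closed}, and $\T$ is closed. Each property has a recursive first-order axiomatization, and $\omega$-free $H$-fields have asymptotic integration. Beyond this we need only the following results.

\begin{fact}\label{facts}
Let $K$ be an $H$-field.
\begin{enumerate}
\item If $K$ is not grounded and is a directed union of grounded $H$-subfields, then $K$ is $\omega$-free. If $K$ is $\omega$-free, then so is each $H$-subfield $E$ with $\Psi_E$ cofinal in $\Psi$. \cite[11.7.15, 11.7.20]{ADH}
\item If $K$ is $\omega$-free and $\Gamma$ is divisible, then $K$ has an immediate newtonian extension which embeds over $K$, as a valued differential field, into every newtonian $H$-field extension of $K$. \cite[14.5.4]{ADH}
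\item Suppose $K$ is $\omega$-free and newtonian and $\Gamma$ is divisible. If $a,b$ are pseudolimits, in $H$-field extensions of $K$, of the same divergent pseudocauchy sequence in $K$, then there is an isomorphism $K\langle a\rangle\to K\langle b\rangle$ of valued differential fields over $K$ sending $a$ to $b$. \cite[14.0.2, 11.4.7, 11.4.8, 11.4.13]{ADH}
\item If the derivation of $K$ is surjective and $K$ is a directed union of spherically complete grounded $H$-subfields, then $K$ is newtonian. \cite[15.0.1]{ADH}
\item If $K$ is closed and $M$ is a $|K|^+$-saturated closed $H$-field, then every embedding into $M$ of an $\omega$-free $H$-subfield of $K$ extends to $K$. \cite[Section~16.2]{ADH}
\end{enumerate}
\end{fact}

\begin{lemma}\label{constants}
Let $K\subseteq L$ be $H$-fields, let $\chi_1,\dots,\chi_n\in C_L$ be linearly independent over $C_K$, and let $a_1,\dots,a_n\in K$. Then $v(\sum_k\chi_ka_k)=\min_kva_k$. The ordered valued differential field $K(C_L)$ is determined by $K$ and the ordered field extension $C_K\subseteq C_L$.
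\end{lemma}
\begin{proof}
Let $a\ne0$ be an $a_k$ of least valuation, and take $c_k\in C_K$ with $a_k/a-c_k\prec1$. Then $c:=\sum_k\chi_kc_k\ne0$ and $\sum_k\chi_ka_k\sim ca$. This determines both valuation and sign.
\end{proof}

\begin{definition}\label{logfield}
A \textbf{logarithmic field} is an $H$-field $K$ with a subgroup $\fL_K$ of $K^{>0}$, whose elements are called \textbf{monomials}, subject to (L1)--(L4) below. We refer to the elements of $\Psi$ as \textbf{levels}.
\begin{itemize}
\item[(L1)] The valuation maps $\fL_K$ isomorphically onto $\Gamma$, and $V:=\{\fm^\dagger:\fm\in\fL_K\}$ is a $C$-linear subspace of $K$.
\end{itemize}
For a level $\alpha$, let $\g_\alpha$ be the monomial of valuation $\alpha$, and put $V^{>\alpha}:=\{z\in V:vz>\alpha\}$.
\begin{itemize}
\item[(L2)] $\Psi$ is a successor set, with successor map $s$, and has a least element $s0$. For each level $\alpha$ there is a monomial $\ell_\alpha$ with $\ell_\alpha^\dagger=\g_\alpha$. Moreover $\ell_{s0}'=1$ and $\ell_{s\alpha}'=\g_\alpha$.
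\item[(L3)] $K$ is the union of a directed family of \textbf{layers}. A layer is a differential subfield $K_\nu\supseteq C$ whose $\Psi$-set has a largest element $\nu$, with $\ell_\nu\in K_\nu$ and $V=(V\cap K_\nu)+V^{>\nu}$.
\item[(L4)] Let $J\subseteq\Psi$ be bounded above, and let $(X_\beta)_{\beta\in J}$ be a decreasing family, definable in $(K,\fL_K)$, in which each $X_\beta$ is a coset of $V^{>\beta}$ in $V$. Then the $X_\beta$ have a common point.
\end{itemize}
We call a logarithmic field \textbf{newtonian} if its underlying $H$-field is real closed and newtonian.
\end{definition}

\noindent
The map $\fm\mapsto\fm^\dagger$ is an isomorphism $\fL_K\to V$, so $\Gamma$ is a vector space over $C$, and in particular divisible. Each nonzero $z\in V$ satisfies $z\sim c\g_\alpha$ for some level $\alpha$ and $c\in C$. We put $\lambda_\alpha:=-\g_\alpha^\dagger\in V$.

\medskip\noindent
An \textbf{embedding} of logarithmic fields is an embedding of ordered valued differential fields that sends monomials to monomials; it need not respect layers. By (L1) it also sends non-monomials to non-monomials. An extension $K\subseteq L$ is \textbf{faithful} if $\alpha\in\Psi_L$ and $s\alpha\in\Psi_K$ imply $\alpha\in\Psi_K$.

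\begin{lemma}\label{basic}
A logarithmic field $K$ is $\omega$-free, and embeddings preserve $s$ and $s0$. Moreover:
\begin{enumerate}
\item for levels $\alpha<\beta$ we have $\psi(\beta-\alpha)=s\alpha=v(\lambda_\beta-\lambda_\alpha)$;
\item $\lambda_{s\alpha}=\lambda_\alpha+\g_{s\alpha}$;
\item the value group of a layer $K_\nu$ contains no level $\beta>\nu$ of any extension of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (L3) and Fact~\ref{facts}(1), $K$ is $\omega$-free. By (L2), $s\alpha$ and $s0$ are the values at $\alpha$ and $0$ of the successor function $\psi\circ\int$ of~\cite[Section~3]{G}, which embeddings preserve. The Successor Identity~\cite[Lemma~3.4]{G} says that $s\alpha<s\beta$ implies $\psi(\beta-\alpha)=s\alpha$. This gives (1), as $\lambda_\beta-\lambda_\alpha=(\g_\alpha/\g_\beta)^\dagger$. For (2), take logarithmic derivatives in $\g_\alpha=\ell_{s\alpha}\g_{s\alpha}$. In (3), such a $\beta$ would put $\psi(\beta-\nu)=s\nu$ in the $\Psi$-set of $K_\nu$.
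\end{proof}

\begin{remark}\label{PC}
Axiom (L3) is not first-order, but it becomes so if we add a sort for the layers and a membership relation. Thus the logarithmic fields, and also the newtonian ones, are exactly the reducts of the models of a recursive theory. In particular each has arbitrarily saturated elementary extensions of the same kind.
\end{remark}

\begin{example}\label{hyper}
Each $\LL(\eta)$ is a newtonian logarithmic field with $\Psi\cong\eta$. Indeed, $\R[[\fL_\nu]]$ is a real closed, spherically complete, grounded $H$-field whose elements have antiderivatives in $\R[[\fL_{\nu+1}]]$; see~\cite{DHK}. So $\LL(\eta)$ is newtonian by Fact~\ref{facts}(4). The space $V$ consists of the sums $\sum r_\xi\ell_\xi^\dagger$ whose support is bounded in $\eta$. Axioms (L1) and (L2) are clear, and the $\R[[\fL_\nu]]$ serve as layers. Each quotient $V/V^{>\nu}$ is a Hahn product, hence spherically complete, which gives (L4).
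\end{example}

\begin{example}\label{prime}
Let $P$ be the subfield of $\Tlog$ generated by the rational powers of the $\ell_n$, with the power products as monomials. It is a logarithmic field with constant field $\Q$. Here (L4) is trivial, since bounded sets of levels are finite. For every logarithmic field $K$, sending $\ell_n$ to $\ell_{s^{n+1}0}$ gives an embedding $P\to K$, and this extension is faithful.
\end{example}

\section{Adjoining Constants and Levels}\label{levels}

\noindent
\emph{In this section and the next two, $K\subseteq L$ is a faithful extension of logarithmic fields, $C:=C_L$, and $\alpha,\beta,\nu$ range over $\Psi_L$.} Fix an extension $L^*$ of $L$ with a level $\mu>\Psi_L$. We compute in $L^*$, write $\cO$ for its valuation ring, and measure everything against $\mu$:
\[
\delta f:=f'/\g_\mu,\qquad \bar\alpha:=\alpha-\mu,\qquad y_\alpha:=\g_\alpha/\g_\mu .
\]
Let $F$ be the differential field generated by $K$, $C$, $\g_\mu$ and all $\g_\alpha$. We also need three $C$-linear spaces:
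\[
V^+:=\frac{V_L+C\lambda_\mu}{\g_\mu},\qquad
W:=\frac{CV_K+\sum_\alpha C\g_\alpha+\sum_\alpha C\lambda_\alpha+C\lambda_\mu}{\g_\mu},\qquad U:=V^++\cO .
\]
Here $CV_K$ is the $C$-linear span of $V_K$. Note that $W\subseteq F\cap V^+$.

\begin{lemma}\label{estimates}
The following hold:
\begin{enumerate}
\item $\bar\alpha<0$ and $\psi(\bar\alpha)=s\alpha$, so $\alpha<\beta$ implies $[\bar\beta]<[\bar\alpha]$;
\item if $vu\ge\bar\alpha$, then $v(\delta^ju)\ge\bar\alpha+j\,\overline{s\alpha}>2\bar\alpha$, and the first inequality is an equality if $vu=\bar\alpha$;
\item $t_\alpha:=\delta y_\alpha/y_\alpha$ lies in $W$, and $t_\alpha=y_{s\alpha}+t_{s\alpha}\sim y_{s\alpha}$;
\item $\lambda_\mu\notin V_L$, and each nonzero $z\in V^+$ satisfies $z\sim cy_\alpha$ for some $c\in C$ and some $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (3) follow from Lemma~\ref{basic}, since $t_\alpha=(\lambda_\mu-\lambda_\alpha)/\g_\mu$. Part (2) follows by induction on $j$, because $\psi(\bar\alpha+j\,\overline{s\alpha})=s\alpha$. For (4), let $z_0\in V_L$ and $c\in C^\times$, and take a layer $L_\nu$ containing $z_0$. By Lemma~\ref{basic}(3), the element $z_0+c\lambda_\nu$ is zero or has valuation $\le\nu$. So $z_1:=z_0+c\lambda_{s\nu}\in V_L$ has valuation $\le s\nu$, while $v(\lambda_\mu-\lambda_{s\nu})=s^2\nu$. Hence $z_0+c\lambda_\mu\sim z_1$.
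\end{proof}

\noindent
The field $F$ is covered by subfields in which valuations can be read off term by term. They are the field counterparts of the copies of $\N$ and $\Z$ that are inserted into $\Psi$ in~\cite[Section~4]{G}.

\begin{definition}
A \textbf{frame} consists of a layer $K_\nu$ of $K$ and finitely many finite intervals $[\beta,\beta']$ of $\Psi_L$. One of the intervals is $[\nu,\nu]$; the others lie outside $\Psi_K$ and in distinct $s$-orbits. Each interval gives a \textbf{ray} $\{\beta,s\beta,s^2\beta,\dots\}$, on which we define
\[
\tau_\alpha:=y_\alpha\quad\text{for }\beta\le\alpha\le\beta',\qquad \tau_{s\alpha}:=\delta\tau_\alpha/\tau_\alpha\quad\text{for }\alpha\ge\beta'.
\]
Let $Y$ be the union of the rays. The frame determines
\[
G:=K_\nu(C)(\tau_\alpha:\alpha\in Y),\qquad W_\nu:=\frac{C(V_K\cap K_\nu)}{\g_\mu},\qquad W_G:=W_\nu+\sum_{\alpha\in Y\setminus\{\nu\}}C\tau_\alpha .
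\]
\end{definition}

\noindent
By faithfulness, all rays except that of $\nu$ are disjoint from $\Psi_K$.

\begin{lemma}[Frame Lemma]\label{frame}
For any frame:
\begin{enumerate}
\item $\tau_\alpha\sim y_\alpha$ for $\alpha\in Y$, and $W_G\subseteq G\cap(W+\cO)$;
\item $G$ is the differential field generated by $K_\nu$, $C$, $\g_\mu$ and the $\g_\alpha$ with $\alpha$ in one of the intervals;
\item the $\bar\alpha$ with $\alpha\in Y$ are $\Z$-linearly independent over the value group of $K_\nu(C)$;
\item the valuations of the nonzero elements of $W_\nu$ are the $\bar\alpha$ with $\alpha\in\Psi_K$, $\alpha\le\nu$;
\item if $s\alpha\in\Psi_G$, then $W_G$ has an element of valuation $\bar\alpha$.
\end{enumerate}
Every finite subset of $F$ is contained in the field $G$ of some frame.
\end{lemma}
\begin{proof}
If $\tau_\alpha\sim y_\alpha$, then $\delta\tau_\alpha/\tau_\alpha\in t_\alpha+\cO$. So (1) follows by induction from Lemma~\ref{estimates}(3). The same lemma gives, on each ray,
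\begin{equation}\label{derivs}
\delta\tau_\alpha=\tau_\alpha(\tau_{s\alpha}+\dots+\tau_{s\beta'})\quad(\alpha<\beta'),\qquad
\delta\tau_\alpha=\tau_\alpha\tau_{s\alpha}\quad(\alpha\ge\beta').
\end{equation}
With $\g_\mu=\g_\nu/\tau_\nu$ this proves (2), and hence the last sentence of the lemma.

By Lemma~\ref{constants}, $K_\nu(C)$ has the same value group as $K_\nu$. The values $\psi(\bar\alpha)=s\alpha$ for $\alpha\in Y$ are distinct and lie outside $\Psi_K^{\le\nu}$. This gives (3), and also $\Psi_G\subseteq\Psi_K^{\le\nu}\cup s(Y)$. Part (4) follows from (L3) and Lemmas~\ref{constants} and~\ref{basic}(3). Part (5) now follows from faithfulness.
\end{proof}

\begin{prop}\label{embedF}
Let $M$ be a logarithmic field extending $K$. Let $\iota\colon C\to C_M$ be an ordered field embedding over $C_K$, let $\sigma\colon\Psi_L\to\Psi_M$ be an order embedding over $\Psi_K$ that commutes with $s$, and let $\mu^*>\sigma(\Psi_L)$ be a level of $M$. Then $\iota$ extends to an embedding $F\to M$ of ordered valued differential fields over $K$ with $\g_\mu\mapsto\g_{\mu^*}$ and $\g_\alpha\mapsto\g_{\sigma\alpha}$ for all $\alpha$.
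\end{prop}
\begin{proof}
It is enough to treat the field $G$ of one frame. Lemma~\ref{constants} embeds $K_\nu(C)$. Define $\tau_\alpha^*\in M$ for $\alpha\in Y$ by the same recursion as $\tau_\alpha$, using $\sigma\alpha$ and $\mu^*$ in place of $\alpha$ and $\mu$. All $\tau_\alpha$ and $\tau_\alpha^*$ are positive, and both families satisfy~\eqref{derivs}.

For $\gamma$ in the value group of $K_\nu$ and integers $n_\alpha$, the nonzero summands of $\gamma+\sum n_\alpha\bar\alpha$ have distinct $\psi$-values. So the sum has the sign of the summand with least $\psi$-value. The same holds in $M$, and $\sigma$ preserves the order of these $\psi$-values. Hence a polynomial in the $\tau_\alpha$ over $K_\nu(C)$ and the corresponding polynomial in the $\tau^*_\alpha$ have corresponding dominant terms. Thus $\tau_\alpha\mapsto\tau^*_\alpha$ defines the required embedding.
\end{proof}

\section{Linear Relations}\label{linear}

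\noindent
A \textbf{limit cut} is a nonempty downward closed subset $B$ of $\Psi_L$ with no largest element. By Lemma~\ref{estimates}(1), a limit cut gives a convex subgroup, a valuation ring, and its maximal ideal:
\[
\Delta_B:=\{\gamma:|\gamma|<|\bar\alpha|\text{ for all }\alpha\in B\},\qquad
\cO_B:=\{f:vf>\bar\alpha\text{ for all }\alpha\in B\},\qquad \fp_B:=\{f:vf>\Delta_B\}.
\]
\emph{In this section $B$ is a limit cut, and $\equiv$ denotes congruence modulo $\cO_B$.} For $A\in\cO_B[\delta]^m$ and $\alpha\in B$, Lemma~\ref{estimates}(2) gives
\begin{equation}\label{cont}
vu\ge\bar\alpha\ \Longrightarrow\ v(Au)>3\bar\alpha .
\end{equation}
In particular $\cO_B$ is closed under $\delta$, and $u\equiv0$ implies $Au\equiv0$.

\medskip\noindent
We say that $z\in U^m$ is \textbf{$B$-approximable} by a subspace $W'$ of $U$ if for each $\alpha\in B$ there is $w\in(W')^m$ with $v(z-w)>\bar\alpha$. A tuple $A\in\cO_B[\delta]^m$ is \textbf{regular} (at $B$) if its entries are $C$-linearly independent modulo $\fp_B[\delta]$.

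\medskip\noindent
Relations can be made regular by the following device. Suppose $A_k=\sum_lc_{lk}D_l+N_k$, where $c=(c_{lk})$ is a matrix over $C$ and $N_k\in\fp_B[\delta]$. If $v(z-w)>\bar\alpha$ with $\alpha\in B$ large enough, then $N(z-w)\equiv0$, and so
\begin{equation}\label{freeze}
Az\equiv D(cz)+Nw .
\end{equation}

\begin{lemma}[Detection Lemma]\label{detect}
Let $A$ be regular. Then there is $\alpha_0\in B$ such that for all $\alpha\in B$ with $\alpha\ge\alpha_0$ and all $u\in U^m$,
\[
vu=\bar\alpha\ \Longrightarrow\ v(Au)=\bar\alpha+o(\bar\alpha).
\]
\end{lemma}
\begin{proof}
For $c\in C^m$ write $\sum_kc_kA_k=\sum_ja_j(c)\delta^j$. The $a_j(c)$ lie in a finite-dimensional $C$-linear space, so they have only finitely many valuations. Take $\alpha_0\in B$ such that each of these is in $\Delta_B$ or exceeds $2|\bar\alpha_0|$.

Write $u=cy_\alpha+u_1$ with $0\ne c\in C^m$ and $vu_1\ge\overline{s\alpha}$. Then $v(Au_1)>3\,\overline{s\alpha}$ by~\eqref{cont}. In the sum $\sum_ja_j(c)\delta^jy_\alpha$, the terms with $a_j(c)\in\fp_B$ have positive valuation. By regularity there is at least one other term. The other terms have valuations in the cosets $\bar\alpha+j\,\overline{s\alpha}+\Delta_B$, which are distinct because $s\alpha\in B$. So no cancellation occurs.
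\end{proof}

\noindent
We call such an $\alpha_0$ a \textbf{threshold} for $A$. The next lemma is the only place where (L4) is used.

\begin{lemma}[Convergence Lemma]\label{converge}
Fix a frame. Let $A$ be regular with coefficients in $G$, let $f\in G$, and let $z\in U^m$ be $B$-approximable by $W_G$. If $Az\equiv f$, then $z\equiv w$ for some $w\in W_G^m$.
\end{lemma}
\begin{proof}
We may replace $z,f$ by $z-w,f-Aw$ for any $w\in W_G^m$, and we do so without further comment.

\medskip
\textbf{Case 1:} some ray is cofinal in $B$. Choose $\beta$ on that ray beyond the defining interval, and arrange $vz\ge\bar\beta$. Write $\tau_n$ for $\tau_{s^n\beta}$, so $\delta\tau_n=\tau_n\tau_{n+1}$. The levels $s^n\beta$ are consecutive, so there are $c_0,c_1,\ldots\in C^m$ such that
\[
w_n:=c_0\tau_0+\dots+c_n\tau_n\quad\text{satisfies}\quad v(z-w_n)\ge v\tau_{n+1}\quad\text{for all }n.
\]
Take $n_0$ such that $f$ and the coefficients of $A$ lie in the field $G_0$ generated over $K_\nu(C)$ by all the $\tau_\alpha$ other than $\tau_{n_0},\tau_{n_0+1},\dots$. We claim that $c_n=0$ for all $n>n_0$, so that $z\equiv w_{n_0}$.

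By induction on $j$, the element $\delta^j\tau_l$ is a homogeneous polynomial of degree $j+1$ in $\tau_l,\dots,\tau_{l+j}$. In each of its monomials the variables that occur have consecutive indices starting at $l$, and $\tau_l\tau_{l+1}\cdots\tau_{l+j}$ has coefficient $1$. Let $n>n_0$, and view $Aw_n-f$ as a polynomial over $G_0$ in $\tau_{n_0},\tau_{n_0+1},\dots$. Then the coefficient of $\tau_n\cdots\tau_{n+j}$ is $a_j(c_n)$, in the notation of the previous proof. If $c_n\ne0$, then some $a_j(c_n)$ lies outside $\fp_B$, and Lemma~\ref{frame}(3) gives $v(Aw_n-f)<\frac12v\tau_n$. But $Aw_n-f\equiv A(w_n-z)$, which has valuation $>3v\tau_{n+1}$ by~\eqref{cont}. This contradiction proves the claim.

\medskip
\textbf{Case 2:} no ray is cofinal in $B$. It suffices to show that some nontrivial $C$-linear combination of the $z_k$ is congruent to an element of $W_G$. Indeed, a linear change of variables then gives $z_m\equiv0$, and we conclude by induction on $m$.

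Since there are finitely many rays, there is $\alpha_1\in B$ such that $B^{\ge\alpha_1}$ misses $Y$. Arrange $vz\ge\bar\alpha_1$. If $w\in W_G^m$ and $v(z-w)\ge\bar\alpha_1$, then the terms of $w$ involving $\tau_\alpha$ with $\alpha\neq\nu$ have valuation $\ge\bar\alpha_1$, by Lemma~\ref{frame}(4), and so lie in $\cO_B$. Thus $z$ is $B$-approximable by $W_\nu$. We may assume that $z$ is not congruent to an element of $W_\nu^m$. Then the valuations of differences of approximations show that $B\cap\Psi_K^{\le\nu}$ is cofinal in $B$. In particular $B<\nu$, and $y_\nu$ is a unit of $\cO_B$.

Put $\theta_j:=(y_\nu^{-1}\delta)^j\circ y_\nu^{-1}$. These operators form a basis of $\cO_B[\delta]$ as a left $\cO_B$-module, and we now take coefficients with respect to this basis. Its advantage is that
\[
\theta_j(w/\g_\mu)=(\g_\nu^{-1}\partial)^j(w/\g_\nu),
\]
where $\partial$ is the derivation of $L^*$. So $w\mapsto\theta_j(w/\g_\mu)$ restricts to a definable map $K\to K$ preserving $K_\nu$, and $\theta_j$ maps $W_\nu$ into the ring $K_\nu[C]$.

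\smallskip
\emph{Removing the $\tau_\alpha$.} Let $a$ be a coefficient of $A$ of least valuation, so $va\in\Delta_B$. Take $d\ne0$ such that $df$ and the coefficients of $dA$ are polynomials in the $\tau_\alpha$ over $K_\nu[C]$. Consider the power product of the $\tau_\alpha$ in the dominant term of $da$, and take $b\in K_\nu$ with the same valuation as its coefficient there. Extract the coefficient of this power product from $dA$ and from $df$, and divide by $b$. The results $\tilde A$ and $\tilde f$ are defined over $K_\nu[C]$. By Lemma~\ref{frame}(3), the least valuation of a coefficient of $\tilde A$ is $0$, and
\[
v(\tilde Aw-\tilde f)\ \ge\ v(Aw-f)-va\qquad\text{for all }w\in W_\nu^m.
\]
Letting $w$ approximate $z$ and using~\eqref{cont}, we get $\tilde Az\equiv\tilde f$.

\smallskip
\emph{Removing the new constants.} Let $\chi$ range over a basis of $C$ over $C_K$, and write $\tilde A_k=\sum_\chi\chi\tilde A_{k\chi}$ with $\tilde A_{k\chi}$ over $K_\nu$. By Lemma~\ref{constants}, all $\tilde A_{k\chi}$ lie in $\cO_B[\delta]$, and not all lie in $\fp_B[\delta]$. Choose among them a basis $D=(D_1,\dots,D_n)$ of their $C_K$-linear span modulo $\fp_B[\delta]$. The tuple $D$ is regular, again by Lemma~\ref{constants}. By~\eqref{freeze} there is a nonzero matrix $c$ over $C$ such that $\zeta:=cz$ satisfies
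\[
D\zeta\equiv\sum_\chi\chi f_\chi,\qquad\text{with $f_\chi\in K_\nu$, almost all zero.}
\]
It remains to show that $\zeta$ is congruent to an element of $W_\nu^n$. Take a threshold $\alpha_0\in\Psi_K$ for $D$ and arrange $v\zeta\ge\bar\alpha_0$. For each $\chi$ and each $\beta\in\Psi_K$ with $\alpha_0\le\beta<\nu$, put
\[
X_{\chi,\beta}:=\big\{w\in V_K^n:\ vw\ge\alpha_0,\ \ v\big(D(w/\g_\mu)-f_\chi\big)>\tfrac12(\beta-\nu)\big\}.
\]
For fixed $\chi$, this is a decreasing family definable in $K$.

Suppose $\beta\in B$. Then $\beta-\nu=\bar\beta+o(\bar\beta)$. Take an element $\sum_\chi\chi w_\chi/\g_\mu$ of $W_\nu^n$ whose difference with $\zeta$ has valuation $>\bar\beta$. Then $w_\chi\in X_{\chi,\beta}$, by~\eqref{cont} and Lemma~\ref{constants}. So $X_{\chi,\beta}$ is nonempty, and by Lemma~\ref{detect} it is a coset of $(V_K^{>\beta})^n$.

Now apply (L4) in each coordinate, with $J$ the definable set of all $\beta$ for which $X_{\chi,\beta}$ is such a coset. We obtain $w_\chi^*\in V_K^n$ with $vw^*_\chi\ge\alpha_0$ and $D(w_\chi^*/\g_\mu)\equiv f_\chi$. By (L3) we may take $w_\chi^*\in K_\nu^n$, and we take $w^*_\chi=0$ if $f_\chi=0$. Then $w^*:=\sum_\chi\chi w_\chi^*/\g_\mu\in W_\nu^n$ satisfies $v(\zeta-w^*)\ge\bar\alpha_0$ and $D(\zeta-w^*)\equiv0$. Hence $\zeta\equiv w^*$ by Lemma~\ref{detect}.
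\end{proof}

\noindent
The approximations to a given $z$ need not all come from one frame. Detection lets us get around this.

\begin{prop}\label{norelation}
Let $z\in U^m$ be $B$-approximable by $W$. Suppose $Az\equiv f$, where $f\in F$ and the $A_k\in\cO_B[\delta]$ have coefficients in $F$ and are not all in $\fp_B[\delta]$. Then some nontrivial $C$-linear combination of $z_1,\dots,z_m$ lies in $W+\cO_B$.
\end{prop}
\begin{proof}
By~\eqref{freeze} we may assume that $A$ is regular. Let $\alpha_0$ be a threshold, and subtract an element of $W^m$ from $z$ so that $vz\ge\bar\alpha_0$. Take a frame such that $G$ contains $f$ and the coefficients of $A$. As $W_G\subseteq W+\cO$, it suffices to find $w\in W_G^m$ with $z\equiv w$. Suppose there is none, and put
\[
B':=\{\alpha\in B:\ v(z-w)>\bar\alpha\text{ for some }w\in W_G^m\}.
\]
Let $w\in W_G^m$ with $v(z-w)\ge\bar\alpha_0$, for example $w=0$. Then $v(z-w)=\bar\alpha$ with $\alpha\in B$. By Lemma~\ref{detect}, the element $Aw-f$ of $G$ has valuation $\bar\alpha+o(\bar\alpha)$, so $s\alpha\in\Psi_G$. By Lemma~\ref{frame}(5) we can improve the approximation $w$ within $W_G^m$, so $\alpha\in B'$.

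It follows that $B'$ is a limit cut, that $z$ is $B'$-approximable by $W_G$, and that $z\notin W_G^m+\cO_{B'}^m$. Since $\cO_B\subseteq\cO_{B'}$ and $\fp_{B'}\subseteq\fp_B$, the tuple $A$ is regular at $B'$ and $Az-f\in\cO_{B'}$. This contradicts Lemma~\ref{converge} for $B'$.
\end{proof}

\section{The Embedding Theorem}

\noindent
We now pass from linear to polynomial relations. Let $z_1,\dots,z_n\in V^+$, and let $B_1,\dots,B_n$ be limit cuts such that $z_k$ is $B_k$-approximable by $W$. We regard a differential polynomial over $F$, with respect to $\delta$, as an ordinary polynomial $Q$ in finitely many variables $X_e$ indexed by pairs $e=(k,j)$. We evaluate it at the point $p$ with $p_e:=\delta^jz_k$, and we put $B_e:=B_k$.

\medskip\noindent
A choice of $\alpha_k\in B_k$ for each $k$ gives a \textbf{radius} $\rho$, where $\rho_e:=2\bar\alpha_k$. Its \textbf{box} is the set of points $a$ over $L^*$ with $v(a_e-p_e)\ge\rho_e$ for all $e$. By Lemma~\ref{estimates}(2), the box contains the point $(\delta^jw_k)$ whenever $w\in W^n$ and $v(z_k-w_k)\ge\bar\alpha_k$ for all $k$. In particular every box has a point with coordinates in $F$.

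\medskip\noindent
For a multi-index $\bi$, let $Q_\bi$ be the corresponding Taylor coefficient, so $Q(a+u)=\sum_\bi Q_\bi(a)u^\bi$. Put $Q_e:=\partial Q/\partial X_e$ and $\bi\cdot\rho:=\sum_ei_e\rho_e$. We call $Q$ \textbf{stable at $\rho$} if
\begin{equation}\label{stable}
v\big(Q_\bi(a)\big)+\bi\cdot\rho\ >\ v\big(Q(a)\big)\qquad\text{for all }\bi\ne0
\end{equation}
holds for $a=p$. By Taylor expansion, \eqref{stable} then holds for every $a$ in the box, and $Q(a)\sim Q(p)\ne0$. Stability persists when the $\alpha_k$ are increased.

\begin{lemma}[Linearization Lemma]\label{linearization}
Suppose some nonzero $Q$ is stable at no radius. Then there are a cut $B$ among the $B_k$, an element $f\in F$, and operators $A_k\in\cO_B[\delta]$ with coefficients in $F$, not all in $\fp_B[\delta]$, such that
\[
\sum_{B_k=B}A_k(z_k)-f\ \in\ \cO_B .
\]
\end{lemma}
\begin{proof}
Take such a $Q$ of least total degree. It is not constant, and we discard the variables that do not occur in it. Fix a radius $\rho$ at which all $Q_e$ are stable. On the box of $\rho$ the valuation of $Q_e$ has a constant value $\gamma_e\in\Gamma_F$.

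Let $\rho'$ be a radius with $\rho'_e>\rho_e$ for all $e$, so $[\rho'_e]<[\rho_e]$, and let $a$ be in its box. We claim that
\begin{equation}\label{nonlinear}
v\big(Q_\bi(a)\big)+\bi\cdot\rho'\ >\ \min_e\gamma_e\qquad\text{whenever }|\bi|\ge2 .
\end{equation}
Among the $e$ with $i_e\ge1$, choose one with $\rho_e$ largest, and let $\bk$ be obtained from $\bi$ by lowering $i_e$ by $1$. Then $(Q_e)_\bk=i_eQ_\bi$, so the stability of $Q_e$ gives $v(Q_\bi(a))+\bk\cdot\rho>\gamma_e$. Some $e'$ has $k_{e'}\ge1$, and $\rho_{e'}\le\rho_e$. Hence
\[
\bk\cdot(\rho'-\rho)\ \ge\ \rho'_{e'}-\rho_{e'}\ >\ \tfrac12|\rho_e|\ >\ |\rho'_e| .
\]
Adding the two estimates proves~\eqref{nonlinear}.

Next consider the downward closed sets
\[
\Lambda_e:=\{\gamma:\gamma<\gamma_e+\Delta_{B_e}\}.
\]
The elements $\gamma_e+2\bar\alpha$ with $\alpha\in B_e$ are cofinal in $\Lambda_e$, and $\Delta_{B_e}$ is the group of all translations preserving $\Lambda_e$. Choose $e_0$ with $\Lambda_{e_0}$ smallest, put $B:=B_{e_0}$, and multiply $Q$ by an element of $F^\times$ so that $\gamma_{e_0}=0$. Now $\cO_B$ consists of the elements whose valuation is not in $\Lambda_{e_0}$. No $\gamma_e$ lies in $\Lambda_{e_0}$. Call $e$ \emph{active} if $\Lambda_e=\Lambda_{e_0}$. In that case $\Delta_{B_e}=\Delta_B$, so $B_e=B$. Choose $\rho'$ so large that $\gamma_e+\rho_e'\notin\Lambda_{e_0}$ for all inactive $e$.

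We have $Q(p)\in\cO_B$. Otherwise $v(Q(p))$ lies in every $\Lambda_e$, so by increasing $\rho'$ we get $\gamma_e+\rho'_e>v(Q(p))$ for all $e$; together with~\eqref{nonlinear} this makes $Q$ stable at $\rho'$.

Finally, take $a$ in the box of $\rho'$ with coordinates in $F$, and expand $Q(p)$ around $a$. The nonlinear terms lie in $\cO_B$ by~\eqref{nonlinear}, and so do the inactive linear terms. Thus
\[
Q(a)+\sum_{e\text{ active}}Q_e(a)(p_e-a_e)\ \in\ \cO_B .
\]
All $Q_e(a)$ lie in $F\cap\cO_B$, and $Q_{e_0}(a)\asymp1$. So this is a relation of the required form.
\end{proof}

\begin{thm}[Embedding Theorem]\label{embedding}
Suppose $L$ is newtonian, and let $M$ be an $|L|^+$-saturated newtonian logarithmic field extending $K$. Let $\iota\colon C\to C_M$ and $\sigma\colon\Psi_L\to\Psi_M$ be as in Proposition~\ref{embedF}. Then there is an additive map $h\colon V_L\to V_M$ that is the identity on $V_K$ and satisfies
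\[
h(cz)=\iota(c)h(z),\qquad v(hz)=\sigma(vz),\qquad h(\g_\alpha)=\g_{\sigma\alpha},\qquad h(\lambda_\alpha)=\lambda_{\sigma\alpha}
\]
for $c\in C$, $0\ne z\in V_L$ and $\alpha\in\Psi_L$. For every such $h$ there is an embedding $L\to M$ over $K$ that extends both $\iota$ and $h$.
\end{thm}
\begin{proof}
Saturation gives a level $\mu^*>\sigma(\Psi_L)$ in $M$. Extend $\iota$ to $F$ by Proposition~\ref{embedF}.

\medskip
\textbf{Step 1:} existence of $h$. On the $C$-linear span of $V_K$, the $\g_\alpha$ and the $\lambda_\alpha$, let $h$ be $\iota$. Suppose $h$ is defined on a subspace $V'$ containing this span, and $z\in V_L\setminus V'$. Since $V'$ contains every $\g_\alpha$, the set of levels $v(z-w)$ with $w\in V'$ has no largest element. By saturation there is $z^*\in V_M$ with $v(z^*-hw)\ge\sigma(v(z-w))$ for all $w\in V'$. Comparing $w$ with a better approximation shows that equality holds. So we can put $hz:=z^*$, and we finish by Zorn's lemma.

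\medskip
Now let any $h$ as in the statement be given. Extend it to $V_L+C\lambda_\mu$ by $\lambda_\mu\mapsto\lambda_{\mu^*}$. The proof of Lemma~\ref{estimates}(4) shows that $v(hz)=\sigma(vz)$ still holds. Dividing by $\g_\mu$ and $\g_{\mu^*}$, we regard $h$ as a map on $V^+$. It agrees with $\iota$ on $W$.

\medskip
\textbf{Step 2:} adjoining $V^+$. For $z\in V^+\setminus W$ put
\[
B(z):=\{\alpha:\ v(z-w)>\bar\alpha\text{ for some }w\in W\}.
\]
As $W$ contains every $y_\alpha$, this is a limit cut, and $z\notin W+\cO_{B(z)}$. Let $Z$ be a subspace of $V^+$ containing $W$, with $Z/W$ finite-dimensional. The subspaces $W\cup\{z\in Z\setminus W:B(z)\supseteq B\}$ form a finite flag. Choose a basis $z_1,\dots,z_n$ of $Z$ modulo $W$ adapted to this flag, and put $B_k:=B(z_k)$. Then each nontrivial combination $z$ of the $z_k$ with $B_k=B$ has $B(z)=B$, and so is not in $W+\cO_B$. By Proposition~\ref{norelation} and Lemma~\ref{linearization}, every nonzero $Q$ is stable at some radius.

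Given such a $Q$ and radius, take $w\in W^n$ with $v(z_k-w_k)\ge\bar\alpha_k$ for all $k$. Then $Q(z)\sim Q(w)\ne0$. At the point $(\delta^jw_k)$, the inequalities~\eqref{stable} compare valuations of elements of $F$, so $\iota$ preserves them. Also $v(hz_k-\iota w_k)\ge\sigma\alpha_k-\mu^*$, and Lemma~\ref{estimates}(2) applies in $M$ as well. Hence $(\iota Q)(hz)\sim\iota(Q(w))$.

Thus $z_k\mapsto hz_k$ extends $\iota$ to an embedding $F\langle Z\rangle\to M$ of ordered valued differential fields, and $F\langle Z\rangle$ has the same value group as $F$. Letting $Z$ vary, we embed $F\langle V^+\rangle$. We restrict this embedding to the subfield $E:=K(C)\langle V_L\rangle$ of $L$ and still call it $\iota$.

\medskip
\textbf{Step 3:} adjoining the monomials. Let $\fN\subseteq E$ be the group generated by $\fL_K$ and the $\g_\alpha$. By Lemma~\ref{frame}, $\Gamma_F=v(\fN)+\Z\mu$. The group $\Gamma_L$ is divisible and does not contain $\mu$, by Lemma~\ref{basic}(3). Hence $\Gamma_E=v(\fN)$.

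For $\fm\in\fL_L$, let $\fm^*$ be the monomial of $M$ with $(\fm^*)^\dagger=\iota(\fm^\dagger)$. This is a group morphism that agrees with $\iota$ on $\fN$. Representatives of the cosets of $\fN$ in $\fL_L$ have distinct valuations modulo $\Gamma_E$, so they form a basis of the ring $E[\fL_L]$ over $E$. Therefore $\sum a_\fm\fm\mapsto\sum\iota(a_\fm)\fm^*$ is a well-defined morphism of differential rings.

Let $a\in E^\times$ and $\fm\notin\fN$. Then $a\fm\not\asymp1$, so the element $(a\fm)^\dagger$ of $E$ is $\asymp\g_\alpha$ for some $\alpha$. Its image $(\iota(a)\fm^*)^\dagger$ has the same sign and is $\asymp\g_{\sigma\alpha}$. Hence $\iota(a)\fm^*\not\asymp1$, and $\iota(a)\fm^*\succ1$ iff $a\fm\succ1$. So dominant terms correspond, and $\iota$ extends to an embedding of $E(\fL_L)$ that sends monomials to monomials.

\medskip
\textbf{Step 4:} the immediate extension. Take a maximal differential subfield $E'\supseteq E(\fL_L)$ of $L$ with an extension of $\iota$ to a valued differential field embedding $E'\to M$. This embedding preserves the ordering, since each nonzero element of $L$ is $\sim c\fm$ with $c\in C$ and $\fm\in\fL_L$. By Fact~\ref{facts}(1), $E'$ is $\omega$-free, so by Fact~\ref{facts}(2) and maximality it is newtonian. As $L$ is an immediate extension of $E'$, an element of $L\setminus E'$ would be a pseudolimit of a divergent pseudocauchy sequence in $E'$. The image of this sequence has a pseudolimit in $M$, and Fact~\ref{facts}(3) would then contradict maximality. So $E'=L$.
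\end{proof}

\section{The Theory of a Logarithmic Field}

\noindent
We construe logarithmic fields as structures for the language of ordered valued differential fields with a unary predicate for the monomials. The ordered set $\Psi$ is interpretable, so the ``only if'' directions of Theorem~B are clear.

\begin{proof}[Proof of Theorem B]
Suppose $K\subseteq L$ and $\Psi_K\preccurlyeq\Psi_L$, so the extension is faithful. By Remark~\ref{PC}, take an $|L|^+$-saturated newtonian logarithmic field $K_1\succcurlyeq K$. There are an elementary embedding $\Psi_L\to\Psi_{K_1}$ over $\Psi_K$ and an embedding of real closed fields $C_L\to C_{K_1}$ over $C_K$. By Theorem~\ref{embedding} we may assume $K\subseteq L\subseteq K_1$ with $\Psi_L\preccurlyeq\Psi_{K_1}$. Repeating the argument gives a chain
\[
K\subseteq L\subseteq K_1\subseteq L_1\subseteq K_2\subseteq\cdots
\]
with $K\preccurlyeq K_1\preccurlyeq\cdots$ and $L\preccurlyeq L_1\preccurlyeq\cdots$. The two elementary chains have the same union, so $K\preccurlyeq L$.

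Next suppose only that $\Psi_K\equiv\Psi_L$, and take $K_1$ as before. Both $L$ and $K_1$ extend the field $P$ of Example~\ref{prime} faithfully. There is an elementary embedding $\Psi_L\to\Psi_{K_1}$, and it fixes $\Psi_P$. Theorem~\ref{embedding}, applied over $P$, lifts it to an embedding $L\to K_1$. This embedding is elementary by the first part, so $L\equiv K$.

Finally, add the theory of $\Psi_K$ to the recursive theory of Remark~\ref{PC}. We have just shown that the resulting theory proves or refutes each sentence in the language of $K$. If the theory of $\Psi_K$ is decidable, a search for proofs therefore decides the theory of $K$.
\end{proof}

\begin{proof}[Proof of Corollary C]
By a theorem of Mostowski and Tarski~\cite{DMT}, each ordinal has a decidable theory as an ordered set. Moreover, two distinct ordinals are elementarily equivalent iff both are $\ge\omega^\omega$ and they have the same remainder modulo $\omega^\omega$, and the nonzero multiples of $\omega^\omega$ form an elementary chain. Now apply Theorem~B to Example~\ref{hyper}.
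\end{proof}

\section{Transseries over Logarithmic Transseries}

\noindent
To bring in $\T$, we isolate the way in which it extends $\Tlog$.

\begin{definition}
A \textbf{logarithmic pair} $(\hat K,K)$ consists of a logarithmic field $K$ in which every level other than $s0$ is a successor, and an $H$-field extension $\hat K$ of $K$ with the same constants, such that:
\begin{itemize}
\item[(P1)] each finite-dimensional $K$-linear subspace of $\hat K$ has a basis whose valuations are distinct modulo $\Gamma_K$;
\item[(P2)] for each $\gamma\in\Psi_{\hat K}$, either $\gamma<s0$ or $\alpha\le\gamma<s\alpha$ for some $\alpha\in\Psi_K$;
\item[(P3)] for each $\gamma\in\Gamma_{\hat K}\setminus\Gamma_K$ there is $\beta\in\Gamma_K$ with $\psi(\gamma-\beta)\notin\Psi_K$.
\end{itemize}
The pair is \textbf{closed} if $K$ is newtonian and $\hat K$ is a closed $H$-field. An \textbf{extension} $(\hat L,L)$ of $(\hat K,K)$ is a logarithmic pair such that $\hat K\subseteq\hat L$ as $H$-fields and $K\subseteq L$ as logarithmic fields.
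\end{definition}

\noindent
Conditions (P1)--(P3) are first-order, so Remark~\ref{PC} applies to closed pairs as well. The ordered set $\Psi_K$ is a model of the theory of $(\N;<)$, which has quantifier elimination once $s$ and the least element are named. So in an extension of pairs we always have $\Psi_K\preccurlyeq\Psi_L$.

\begin{lemma}\label{Tpair}
$(\T,\Tlog)$ is a closed logarithmic pair.
\end{lemma}
\begin{proof}
Let $\T_m$ be the field of exponential transseries in $\ell_m$; see~\cite[Appendix~A]{ADH}. Then $\T$ is the increasing union of the $H$-subfields $\T_m$, the field $\T_m$ contains $\R[[\fL_m]]$, and $\max\Psi_{\T_m}=v(\ell_m^\dagger)$. This gives (P2), and also $\Gamma_{\T_m}\cap\Gamma_{\log}=v(\fL_m)$.

Since $\R[[\fL_m]]$ is spherically complete and has the same residue field as $\T_m$, each finite-dimensional $\R[[\fL_m]]$-linear subspace of $\T_m$ has a basis whose valuations are distinct modulo $v(\fL_m)$; see~\cite{Baur}. They are then distinct modulo $\Gamma_{\log}$, which gives (P1).

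For (P3), let $\gamma\in\Gamma_{\T_m}\setminus\Gamma_{\log}$. If $\psi(\gamma)=v(\ell_n^\dagger)$, then $n\le m$, and subtracting $v(\ell_n^c)$ for a suitable real $c$ increases $\psi(\gamma)$. This can happen at most $m+1$ times.
\end{proof}

\begin{lemma}\label{pairext}
If $(\hat L,L)$ extends $(\hat K,K)$, then $\Gamma_{\hat K}\cap\Gamma_L=\Gamma_K$ and $\hat K\cap L=K$. The ordering of $\Gamma_{\hat K}+\Gamma_L$ is determined by $(\hat K,K)$ and the extension $K\subseteq L$.
\end{lemma}
\begin{proof}
By (P3), an element of $\Gamma_{\hat K}+\Gamma_L$ not visibly in $\Gamma_L$ can be written as $\gamma+\beta$, where $\beta\in\Gamma_L$ and $\gamma\in\Gamma_{\hat K}$ is nonzero with $\psi(\gamma)\notin\Psi_K$. By (P2), $\psi(\gamma)$ lies below $s0$ or strictly between two consecutive levels of $K$, and these are still consecutive in $L$. So $\psi(\gamma)\notin\Psi_L$, and its position relative to $\Psi_L$ is determined. Hence $\gamma\notin\Gamma_L$, and the sign of $\gamma+\beta$ is determined.

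If $f\in\hat K\setminus K$, then by (P1) some nonzero element of $K+Kf$ has valuation outside $\Gamma_K$, hence outside $\Gamma_L$. So $f\notin L$.
\end{proof}

\begin{prop}\label{pairembed}
Let $(\hat L,L)$ and $(\hat M,M)$ be closed pairs extending a logarithmic pair $(\hat K,K)$, with $\hat M$ being $|\hat L|^+$-saturated. Then each embedding $\iota\colon L\to M$ over $K$ extends to an embedding $\hat L\to\hat M$ over $\hat K$ under which the preimage of $M$ is $L$.
\end{prop}
\begin{proof}
By (P1), each element of $L\otimes_K\hat K$ has the form $\sum a_k\otimes b_k$ with the $vb_k$ distinct modulo $\Gamma_K$. By Lemma~\ref{pairext}, the nonzero terms $a_kb_k$ have distinct valuations, and so do the nonzero terms $\iota(a_k)b_k$, in the same order. Hence $\sum a_kb_k\mapsto\sum\iota(a_k)b_k$ embeds the compositum $L\hat K$ into $\hat M$ as an ordered valued differential field.

This compositum contains all constants of $\hat L$, and its $\Psi$-set is cofinal in $\Psi_{\hat L}$ by (P2). So it is an $\omega$-free $H$-subfield of $\hat L$, and Fact~\ref{facts}(5) extends the embedding to $\hat L$. For the last claim, apply Lemma~\ref{pairext} to the image of $(\hat L,L)$ and its extension $(\hat M,M)$.
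\end{proof}

\begin{thm}\label{pairtheory}
The theory of closed logarithmic pairs is complete, model complete and decidable.
\end{thm}
\begin{proof}
Let $(\hat K,K)\subseteq(\hat L,L)$ be closed pairs. By Theorem~\ref{embedding} and Proposition~\ref{pairembed}, the larger pair embeds over the smaller one into a sufficiently saturated elementary extension of the smaller one. As in the proof of Theorem~B, the inclusion is therefore elementary.

Now take an inclusion between arbitrary models of the theory, regard it as one structure, and pass to a special elementary extension of large cardinality. Special models of a complete theory are determined by their cardinality, so both members are now reducts of models of the recursive theory of Remark~\ref{PC}, that is, closed pairs. This proves model completeness.

All closed pairs extend the logarithmic pair $(P,P)$. So each of them embeds into a sufficiently saturated elementary extension of any other, again by Theorem~\ref{embedding} and Proposition~\ref{pairembed}. This gives completeness. Decidability follows as for Theorem~B.
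\end{proof}

\section{Definable Sets}

\noindent
\emph{In this section $K$ is a newtonian logarithmic field.} Together with Lemma~\ref{Tpair} and Theorem~\ref{pairtheory}, the following result completes the proof of Theorem~A. For part (3) of that theorem, note that $\fm\mapsto v(\fm^\dagger)$ maps the definable set $\{\fm\in\fL:\fm^\dagger\in\fL\}=\{\ell_0,\ell_1,\dots\}$ bijectively onto $\Psi$.

\begin{thm}\label{induced}
The following hold:
\begin{enumerate}
\item Every definable subset of $C_K^m\times\Psi_K^n$ is a finite union of products of a semialgebraic set with a set definable in $(\Psi_K;<)$.
\item If every level other than $s0$ is a successor, then every definable subset of $C_K^m\times\Gamma_K^n$ is definable in the asymptotic couple $(\Gamma_K,\psi)$ with scalar field $C_K$.
\item If $(\hat K,K)$ is a closed pair, then every subset of $K^n$ definable in the pair is definable in the logarithmic field $K$.
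\end{enumerate}
\end{thm}
\begin{proof}
In each case, let $a$ and $b$ be tuples from an elementary extension $L$ of $K$, chosen as in Remark~\ref{PC}, that have the same type over $K$ in the smaller structure. By compactness it suffices to show that they have the same type over $K$ in the full structure. Let $M$ be an $|L|^+$-saturated elementary extension of $L$, again as in Remark~\ref{PC}.

For (1), take elementary embeddings $C_L\to C_M$ over $C_K$ and $\Psi_L\to\Psi_M$ over $\Psi_K$ that together send $a$ to $b$. Theorem~\ref{embedding} lifts them to an embedding $L\to M$ over $K$, which is elementary by Theorem~B.

For (2), take an elementary embedding $(C_L,\Gamma_L)\to(C_M,\Gamma_M)$ over $(C_K,\Gamma_K)$ that sends $a$ to $b$, and let $\sigma$ be its restriction to $\Psi_L$. The isomorphisms $v\fm\mapsto\fm^\dagger$ transport it to a map $h\colon V_L\to V_M$ with $v(hz)=\sigma(vz)$ and $h(\lambda_\alpha)=\lambda_{\sigma\alpha}$. Since $\g_{s0}\in V_K$ and $\g_{s\alpha}=\lambda_{s\alpha}-\lambda_\alpha$, we also have $h(\g_\alpha)=\g_{\sigma\alpha}$ for all $\alpha$. So Theorem~\ref{embedding} extends $h$ to an embedding $L\to M$. It induces the given maps on constants and on the value group, and it is elementary by Theorem~B.

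For (3), take $L$ and $M$ to be the second components of elementary extensions of the pair. An elementary embedding $L\to M$ over $K$ that sends $a$ to $b$ extends to the pairs, over $\hat K$, by Proposition~\ref{pairembed}. The extension is elementary by Theorem~\ref{pairtheory}.
\end{proof}

\section{Final Remarks}\label{final}

\noindent
Theorem~A fails if $\fL$ is replaced by the group $\mathfrak{M}$ of all monomials of $\T$. The reason is the known wildness of truncation; see~\cite{Camacho}. Indeed, $\{f:f'\in\mathfrak{M}^\dagger\}$ is the set of transseries without infinitesimal terms, so truncation at a monomial is definable in $(\T,\mathfrak{M})$. The tails of $1+x^{-1}+x^{-2}+\cdots$ then define the set $\{x^{-n}:n\in\N\}$, and applying $\fm\mapsto-x\fm^\dagger$ defines $\N$. In $(\T,\Tlog,\fL)$, by contrast, even the set of $\ell_n$ with $n$ even is undefinable.

\medskip\noindent
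Here are some questions that our proofs leave open.
\begin{enumerate}[(1)]
\item Our axioms use an auxiliary sort for the layers. Is there a natural axiomatization without it?
\item In what natural language does $(\T,\Tlog,\fL)$ eliminate quantifiers?
\item Does $(\T,\Tlog,\fL)$ have NIP? Does $\LL(\eta)$ with its monomial group?
\item Is every successor set with a least element the $\Psi$-set of a newtonian logarithmic field?
\item For which groups $\fN$ with $\fL\subseteq\fN\subseteq\mathfrak{M}$ is $(\T,\fN)$ decidable?
\end{enumerate}

\end{document}
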